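\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}

\title[On the frequency of primitive Galois groups]{On the frequency of primitive Galois groups among algebraic numbers of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count algebraic numbers of degree $d$ and Mahler measure at most $M$ whose Galois group is a given primitive group $G$ other than $A_d$ and $S_d$. A single number field with group $G$ contains about $M^2$ of them. We prove that all such fields together contain only $O(M^{2+\eta})$, where $\eta\to0$ as $d\to\infty$, unless $G$ lies in one of two explicit families of rank $3$. For these two families we obtain the exponent $6.1$ in large degree. The same bounds hold for integer polynomials with coefficients at most $M$. The proof rests on a form of the determinant method in which only subvarieties of bounded degree play a role.
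\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Qb\subset\C$ be the field of algebraic numbers and let $H$ be the absolute multiplicative Weil height. If $\alpha\in\Qb$ has degree $d$, then $H(\alpha)^d$ is its Mahler measure. By the \emph{group of $\alpha$} we mean the Galois group of its minimal polynomial, viewed as a subgroup of $S_d$ up to conjugacy. Masser and Vaaler \cite{MV} proved that the number of $\alpha$ of degree $d$ with $H(\alpha)^d\le M$ is asymptotic to a constant times $M^{d+1}$, and almost all of these $\alpha$ have group $S_d$.

Dill \cite{Dill} asked how often a single height value is taken, and found that the answer depends on the group. For instance, a value $\mathcal H$ is taken only $O(\mathcal H^\epsilon)$ times by numbers with primitive group that have some, but not all, of their conjugates in the open unit disk \cite[Theorem 5.2]{Dill}. His count of the height values themselves proceeds by discarding all groups other than $S_d$. In this article we ask how many algebraic numbers an individual group accounts for.

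For monic integer polynomials with coefficients at most $M$, this question goes back to van der Waerden \cite{vdW}. Dietmann \cite{Die} bounded the number with group $G$ by $M^{d-1+1/[S_d:G]+\epsilon}$. Widmer \cite{Wi} treated imprimitive groups, where the exponent can be about $d/2$, as square roots show. For lower bounds in the case of $A_d$, see \cite{BBM}. For the primitive groups other than $A_d$ and $S_d$, Bhargava \cite{Bh}, building on \cite{LOT}, obtained the exponent $d-cd/(\log d)^2$ in general and $O(\sqrt d(\log d)^2)$ for certain wreath products. The first of these was improved to $d-cd/\log d$ by Lemke Oliver \cite{LO}, and several families were treated by Ben-Porath \cite{BP1}. Very recently, Ben-Porath \cite{BP2} obtained the exponent $7$ for monic polynomials and all of these groups. He uses the uniform Bombieri--Lang theorem of Alp\"oge et al.\ and bounds for the Fujita invariants of subvarieties of $\Af^d/G$.

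We determine the exponent for algebraic numbers, up to an error that tends to $0$ with growing degree. For a transitive group $G\subset S_d$, set
\[ N(G,M)=|\{\alpha\in\Qb;\ [\Q(\alpha):\Q]=d,\ H(\alpha)^d\le M,\text{ and the group of $\alpha$ is $G$}\}|. \]
If $G$ is primitive and occurs over $\Q$, then Schanuel's theorem \cite{Sch}, applied to a single field, gives
\begin{equation}\label{eq:lower}
N(G,M)\gg M^2\qquad(M\to\infty).
\end{equation}
We call $G$ \emph{exceptional} if either $d=\binom r2$ and $G$ is $A_r$ or $S_r$ acting on $2$-element subsets, or $d=r^2$ and $A_r\times A_r\subset G\subset S_r\wr S_2$ acts on an $r\times r$ grid.

\begin{thm}\label{thm:main}
For every $\eta>0$ there exists $d_0$ with the following property. Let $d\ge d_0$ and let $G\subset S_d$ be a primitive group that does not contain $A_d$. Then:
\begin{enumerate}[label=(\roman*)]
\item $N(G,M)\ll_{d,\eta}M^{2+\eta}$ if $G$ is not exceptional, and
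\item $N(G,M)\ll_{d,\eta}M^{2+3e/2+\eta}$ if $G$ is exceptional.
\end{enumerate}
\end{thm}

By \eqref{eq:lower}, the number $2$ in (i) cannot be lowered. In (ii), we have $2+3e/2<6.1$. In terms of the height, a group as in (i) accounts for $O(\mathcal H^{(2+\eta)d})$ of the roughly $\mathcal H^{d(d+1)}$ numbers of degree $d$ and height at most $\mathcal H$. The Mahler measure of a polynomial is comparable to its largest coefficient, so summing over the content gives the following.

\begin{cor}\label{cor:poly}
The bounds of Theorem \ref{thm:main} also hold for the number of polynomials in $\Z[t]$, monic or not, of degree $d$ with Galois group $G$ and coefficients at most $M$ in absolute value.
\end{cor}

For large $d$, this improves on \cite{BP2} for every primitive group other than $A_d$ and $S_d$. Using the trivial bound for $d<d_0$, we also get a statement for all degrees.

\begin{cor}
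There is an absolute constant $C$ such that $N(G,M)\ll_dM^C$ for all $d$ and all primitive groups $G\subset S_d$ not containing $A_d$.
\end{cor}

We do not compute $d_0$, and we do not improve on \cite{BP2} in small degree. We do not claim that (ii) is sharp, or that (i) is sharp for monic polynomials.

As in \cite{BP2}, we count rational points on a quotient by $G$, but we make no use of the Bombieri--Lang theorem. Our tool is the determinant method of Bombieri--Pila \cite{BoPi} and Heath-Brown \cite{HB}, in the global form due to Salberger \cite{Sa}. The usual obstacle in high dimension is that the auxiliary hypersurfaces cut out varieties of enormous degree that may be singular modulo many primes. In Section \ref{sec:large} we show that such varieties can be cut further at almost no cost. The model for this is Salberger's treatment of curves on surfaces, and the additional ingredient is a Wronskian argument in the style of Stepanov and St\"ohr--Voloch \cite{SV}.

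Varieties of bounded degree are treated in Section \ref{sec:bounded}. There we use the Frobenius congruences $\alpha_i^p\equiv\alpha_{g(i)}$ between conjugates, which Dobrowolski \cite{Do} exploited for another purpose. Sections \ref{sec:small} and \ref{sec:bases} show that the varieties of dimension small compared to $d$ contribute little. They use the classification of finite simple groups. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

Varieties are taken over $\Qb$ unless stated otherwise. The degree of an affine variety is that of its projective closure, and the degree of a polynomial is its total degree. The height of $x\in\Q^n$ is the height of $(1:x)\in\Pj^n(\Q)$. We write $u_+=\max\{u,0\}$, and $G_I$ is the pointwise stabilizer of $I\subset\{1,\dots,d\}$.

\section{Some useful lemmas}\label{sec:lemmas}

Let $W\subset\Af^n$ be irreducible of dimension $m$, codimension $c$ and degree $D$. A subset $Y\subset W$ is \emph{$T$-dense} in $W$ if every polynomial of degree at most $T$ that vanishes on $Y$ vanishes on $W$. For $\delta\in\mathbb N$, we say that $W$ has \emph{level} $\delta$ if it is an irreducible component of the zero set of some family of polynomials of degree at most $\delta$. In that case $D\le\delta^n$ by B\'ezout's theorem.

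Consider the space of polynomials of degree at most $k$. Let $h(k)$ be the codimension of the subspace of those that vanish on $W$. Let $h_2(k)$ be the codimension of the subspace of those that vanish on $W$ together with their first partial derivatives. Chardin \cite{Ch} proved that
\begin{equation}\label{eq:chardin}
h(k)\le D\binom{k+m}{m}.
\end{equation}
The first inequality in the next lemma is essentially due to Chardin and Philippon \cite{CP}.

\begin{lem}\label{lem:hilbert}
Suppose that $W$ has level $\delta$ and $c\ge1$. Set $\kappa=2n\delta+1$. For $k\ge\kappa$ we have
\[ h(k)\ge D\binom{k-\kappa+m}{m}\qquad\text{and}\qquad h_2(k)\ge(c+1)D\binom{k-\kappa+m}{m}. \]
\end{lem}

\begin{proof}
Choose general linear coordinates $(y,z)\in\Af^m\times\Af^c$. The generic fibre of $y\colon W\to\Af^m$ consists of $D$ points of $\Omega^c$, where $\Omega$ is an algebraic closure of $\Qb(y)$. General linear combinations of the given equations provide $f_1,\dots,f_c\in\Omega[z]$ of degree at most $\delta$ that have these points as isolated common zeroes.

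Write $f_i(z)-f_i(z')=\sum_ja_{ij}(z,z')(z_j-z_j')$ and let $\Delta(z,z')=\det(a_{ij})$. Fix one of the points $\zeta$, and let $\mathcal O$ be the local ring of $\Omega[z']/(f_1,\dots,f_c)$ at $\zeta$. Then $\Delta(\zeta,z')$ generates the socle of $\mathcal O$, and in particular is non-zero in $\mathcal O$ (see \cite{SS}). If $\zeta'$ is another of the points, then $\Delta(\zeta',z')$ annihilates all $\zeta'_j-z'_j$ in $\mathcal O$. One of these is a unit, so $\Delta(\zeta',z')=0$ in $\mathcal O$. Applying a suitable linear functional on $\mathcal O$ to $\Delta(z,\cdot)$ gives a polynomial $P_\zeta(z)$ of degree at most $c\delta$ that is $1$ at $\zeta$ and $0$ at the other points.

Multiplying the $P_\zeta^2$ by linear polynomials, we can prescribe the values and the first $z$-derivatives at all $D$ points in degree at most $\kappa$. So there are $D$ monomials in $z$ of degree at most $\kappa$ whose vectors of values are linearly independent over $\Omega$, and $(c+1)D$ such monomials whose vectors of values and derivatives are. It remains to multiply these by the monomials in $y$ of degree at most $k-\kappa$.
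\end{proof}

\begin{lem}\label{lem:equations}
There is a constant $C=C(n)$ with the following property. Let $H\ge2$. Suppose that $W$ has level $\delta$, that $c\ge1$, and that the set $Y$ of rational points of $W$ of height at most $H$ is $C\delta$-dense. Then there are $F_1,\dots,F_c\in\Z[x_1,\dots,x_n]$ that vanish on $W$, have degree at most $C\delta$ and coefficients at most $H^{C\delta}$, and whose gradients are linearly independent at the generic point of $W$.
\end{lem}

\begin{proof}
Set $\tau=1/(n+3)$. Choose $k\ll_n\delta$ such that $\binom{k-\kappa+m}{m}\ge(1-\tau)\binom{k+m}{m}$, and set $N=D\binom{k+m}{m}$. Let $\mathcal U$ be the span of $h_2(k)$ monomials of degree at most $k$ that are linearly independent modulo the polynomials vanishing on $W$ with their first derivatives. By \eqref{eq:chardin} and Lemma \ref{lem:hilbert},
\[ (c+1)(1-\tau)N\le\dim\mathcal U\le(n+1)N. \]

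Let $\mathcal U_0\subset\mathcal U$ consist of the polynomials vanishing on $W$. By density, it is defined by vanishing at $N$ or fewer points of $Y$, that is, by at most $N$ linear equations with integer coefficients bounded by $H^k$. By Siegel's lemma \cite{BV}, it has a basis of integer polynomials whose logarithmic norms add up to $O_n(N\delta\log H)$. Discard the basis elements whose logarithmic norm exceeds a large multiple of $\delta\log H$; there are at most $\tau N$ of them. The others span a space $\mathcal U_1$ of dimension at least $(c-(c+2)\tau)N>(c-1)N$.

An element of $\mathcal U_1$ is determined by its gradient along $W$. If these gradients span a space of dimension $\rho$ over $\Qb(W)$, then the element is already determined by $\rho$ suitable partial derivatives along $W$. Hence $\dim\mathcal U_1\le\rho h(k)\le\rho N$, and so $\rho\ge c$.
\end{proof}

\begin{lem}\label{lem:divisibility}
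Consider a square matrix over the ring of integers of a finite extension of $\Q_p$, and a set of $N'$ of its rows. Suppose that for every $t\in\mathbb N$, these rows are congruent modulo $p^t$ to a matrix of rank at most $R(t)$. Then the determinant is divisible by $p$ to the power $\sum_{t\ge1}(N'-R(t))_+$.
\end{lem}

\begin{proof}
Put the chosen rows in Smith normal form. At most $R(t)$ of the elementary divisors are not divisible by $p^t$, since the corresponding diagonal block keeps full rank under any perturbation by multiples of $p^t$. So the stated power of $p$ divides all maximal minors of these rows.
\end{proof}

\section{The case of large degree}\label{sec:large}

In this section we show that on a variety of large degree, a new equation for the rational points can be found in barely higher degree than the old ones. Galois groups play no role here.

\begin{prop}\label{prop:large}
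For all $n\in\mathbb N$ and $\epsilon\in(0,1)$, there exist $E$ and $H_0$ with the following property. Let $W\subset\Af^n$ be irreducible of dimension $m\ge1$, level $\delta$ and degree $D\ge E$, and let $H\ge H_0$. Then the set $Y$ of rational points of $W$ of height at most $H$ is not $\delta H^\epsilon$-dense in $W$.
\end{prop}

\begin{proof}
Set $S=\lceil30/\epsilon\rceil$, $E=\lambda=16\,n!\,S^n$ and $r=\lambda^2$. Implied constants depend only on $n$ and $\epsilon$, and $H$ is large. Suppose that $Y$ is $\delta H^\epsilon$-dense. As $D>1$, we have $c\ge1$. Let $F_1,\dots,F_c$ be as in Lemma \ref{lem:equations}.

\subsubsection*{A Wronskian}
For linear forms $y_1,\dots,y_m,z$, consider the derivation
\[ \xi(P)=\det\frac{\partial(F_1,\dots,F_c,P,y_2,\dots,y_m)}{\partial(x_1,\dots,x_n)}. \]
It is tangent to $W$ and annihilates $y_2,\dots,y_m$. Let $\phi$ be the row vector of the $r$ monomials $y_1^az^b$ with $0\le a,b<\lambda$, and set
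\[ J=\xi(y_1),\qquad w=J\cdot\det(\phi,\xi\phi,\dots,\xi^{r-1}\phi). \]
If the linear forms are general, then $J\ne0$ on $W$. By Bertini's theorem, a general fibre of $(y_2,\dots,y_m)$ on $W$ is then an irreducible curve, on which $z$ has degree $D\ge\lambda$ over $\C(y_1)$. The entries of $\phi$ are linearly independent on this curve, so $w\ne0$ on $W$.

Now $w$ is a polynomial of degree $O(1)$ in the coefficients of the linear forms. We can therefore take these coefficients to be integers of size $O(1)$ and still have $w\ne0$ on $W$. Then $w$ has degree $O(\delta)$ and integer coefficients bounded by $H^{O(\delta)}$. Set
\[ P_0=\delta H^{\epsilon/3},\qquad k=\lfloor\delta H^{2\epsilon/3}\rfloor,\qquad Y'=\{x\in Y;\ w(x)\ne0\}. \]
The set $Y'$ is $k$-dense. For $x\in Y'$, let $n_x\in\mathbb N$ be the product of the common denominator of $x$ and the numerator of $|w(x)|$. We have $\log n_x\ll\delta\log H$.

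\subsubsection*{Counting residue classes}
Let $p\ge P_0$ be prime. We claim that the $x\in Y'$ with $p\nmid n_x$ occupy at most $4Dp^m/\lambda$ residue classes modulo $p$.

For such an $x$, the number $J(x)$ is a $p$-adic unit. So the zeroes of $F_1,\dots,F_c$ in the residue disc of $x$ are parametrized by power series in the $y_j-y_j(x)$ with coefficients in $\Z_p$. They all lie on $W$, since $W$ agrees with this zero set near the smooth point $x$. For $j\ge2$, choose $a_j\in\{0,\dots,p-1\}$ congruent to $y_j(x)$ and impose $y_j=a_j$. This leaves a one-dimensional disc with parameter $t=y_1-y_1(x)$, on which $\xi=J\,d/dt$.

Consider the polynomial
\[ \Phi=\det(\phi^{(p)},\phi,\xi\phi,\dots,\xi^{r-2}\phi), \]
where $\phi^{(p)}$ is the vector of $p$-th powers of the entries of $\phi$. Its degree is at most $2\lambda p$. Since $p>r$, Taylor's formula shows that on our disc
\[ \phi^{(p)}(t)\equiv\phi(0)\equiv\sum_{j=0}^{r-1}\frac{(-t)^j}{j!}\frac{d^j\phi}{dt^j}(t)\pmod{(p,t^r)}. \]
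Only the term $j=r-1$ contributes to $\Phi$. As $w(x)$ is a unit, $\Phi$ is congruent to a unit times $t^{r-1}$ modulo $(p,t^r)$. By Weierstrass preparation, $\Phi$ has exactly $r-1$ zeroes in the disc, counted with multiplicity.

Different residue classes give disjoint discs. For fixed $a_2,\dots,a_m$, the one-dimensional components of $W\cap\{y_2=a_2,\dots,y_m=a_m\}$ have total degree at most $D$. By B\'ezout's theorem, there are at most $p^{m-1}\cdot2\lambda pD/(r-1)\le4Dp^m/\lambda$ classes, as claimed.

\subsubsection*{The determinant}
Let $N=h(k)$, so that $N\ge Dk^m/(2\,m!)$ by Lemma \ref{lem:hilbert}. Choose $N$ monomials of degree at most $k$ that are linearly independent on $W$. By density, there are $N$ points of $Y'$ at which their evaluation matrix is invertible. Multiply the row of each point by the $k$-th power of its denominator. The determinant $\Delta$ is then a non-zero integer with
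\[ \log|\Delta|\le2Nk\log H. \]

Let $P_0\le p\le k$ and let $b_p$ be the number of chosen points with $p\mid n_x$. Expand the monomials in power series on each residue class of the other points. This shows that the other rows are congruent modulo $p^t$ to a matrix of rank at most $4Dp^mt^m/\lambda$. For $t\le Sk/p$, this rank is at most $N/2$ by the choice of $\lambda$. Lemma \ref{lem:divisibility} yields
\[ \ord_p\Delta\ge\Big\lfloor\frac{Sk}p\Big\rfloor\Big(\frac N2-b_p\Big)\ge\frac{SNk}{4p}-\frac{Skb_p}{p}. \]
We have $\sum_{p\ge P_0}b_p(\log p)/p\ll N\delta(\log H)/P_0\ll N$. Mertens' estimate now gives
\[ \log|\Delta|\ge Nk\Big(\frac{S\epsilon}{12}\log H-O(1)\Big). \]
Since $S\epsilon/12>2$, this is a contradiction.
\end{proof}

\section{The case of bounded degree}\label{sec:bounded}

Fix a transitive group $G\subset S_d$. For $g\in S_d$, let $\pi_g(x)=(x_{g(1)},\dots,x_{g(d)})$. Let $\Sigma\subset\Qb^d$ be the set of all tuples $x$ that list the conjugates of a number counted by $N(G,M)$, in such an order that the Galois group is exactly $G$. This set is stable under $G$. For $x\in\Sigma$ there is a surjection $g_x\colon\Gal(\Qb/\Q)\to G$ with $\sigma(x)=\pi_{g_x(\sigma)}(x)$.

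The quotient $\bar X=(\Pj^1)^d/G$ is finite over the space $\Pj^d$ of binary forms of degree $d$. Let $L$ be the pullback of $\mathcal O(1)$, and fix $A\ge|G|$ such that $L^{\otimes A}$ is very ample. Take a $\Z$-basis, containing $1$, of the $G$-invariant integer polynomials of degree at most $A$ in each variable. It embeds $\bar X$ in some $\Pj^n$ and $X=\Af^d/G$ in $\Af^n$. Let $q\colon\Af^d\to X$ be the quotient map and set $\Sigma'=q(\Sigma)$. The points of $\Sigma'$ are rational of height $O(M^A)$ (use \cite[Lemma 3.4]{Dill} for the denominators), and
\[ N(G,M)\le d\,|\Sigma'|. \]

Let $W\subset X$ be irreducible of dimension $m\ge1$. Its \emph{volume} is $\vol(W)=L^m\cdot\bar W$, so that $\deg W=A^m\vol(W)$. The components of $q^{-1}(W)$ are permuted transitively by $G$; let $Z$ be one of them. We call $W$ \emph{admissible} if it is defined over $\Q$, the coordinates $x_1,\dots,x_d$ are distinct as functions on $Z$, and every $\pi_g(Z)$ with $g\in G$ is a Galois conjugate of $Z$.

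Admissibility has two consequences. First, the stabilizer $\Gamma$ of $Z$ in $G$ is a normal subgroup, since Galois conjugates of $Z$ have the same stabilizer. Second, the \emph{matroid of $W$} is $G$-invariant. This is the matroid on $\{1,\dots,d\}$ in which $I$ is independent if the functions $x_i$, $i\in I$, are algebraically independent on $Z$. It has rank $m$. It is represented over $\C$ by the differentials $dx_i$ at a general point of $Z$.

\begin{lem}\label{lem:admissible}
For every $E$ there is $T_0=T_0(G,E)$ such that $W$ is admissible whenever $\deg W\le E$ and $\Sigma'\cap W$ is $T_0$-dense in $W$.
\end{lem}

\begin{proof}
A variety of bounded degree is the zero set of polynomials of bounded degree. So $\Sigma'\cap W$ does not lie in a proper closed subset of $W$ of bounded degree. It lies in $W\cap\sigma(W)$ for all $\sigma$, hence $W$ is defined over $\Q$. For the same reason, some $x\in\Sigma$ lies on exactly one component $Z$ of $q^{-1}(W)$. The point $\sigma(x)=\pi_{g_x(\sigma)}(x)$ then also lies on exactly one component. Therefore $\sigma(Z)=\pi_{g_x(\sigma)}(Z)$ for all $\sigma$, and $g_x$ is surjective. Finally, the coordinates of $x$ are distinct.
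\end{proof}

For $\Lambda\ge1$, let
\[ s(m,\Lambda)=\int_0^m(1-\Lambda F_m(\tau))_+\,d\tau, \]
where $F_m(\tau)$ is the Lebesgue measure of $\{u\in[0,1]^m;\ u_1+\dots+u_m\le\tau\}$. For admissible $W$, define
\begin{equation}\label{eq:theta}
\theta(W)=\min\Big\{2\vol(W)^{-1/m},\ \min_I\frac{m}{d\,s(m,[G:G_I])}\Big\},
\end{equation}
where $I$ runs over the bases of the matroid of $W$. We have $F_m(\tau)\le\tau^m/m!$ and $(m+1)^m\le e^mm!$. It follows that
\begin{equation}\label{eq:thetaorbit}
\theta(W)\le\frac ed\,[G:G_I]^{1/m}\quad\text{for every base $I$}.
\end{equation}
Hoeffding's inequality $F_m(m/2-u)\le\exp(-2u^2/m)$ gives
\begin{equation}\label{eq:hoeffding}
s(m,[G:G_I])\ge\Big(1-\frac1m\Big)\Big(\frac m2-\sqrt{m\log(m|G|)}\Big).
\end{equation}

\begin{prop}\label{prop:bounded}
Let $\epsilon>0$ and let $W$ be admissible of degree at most $E$. If $M$ is large in terms of $G$, $E$ and $\epsilon$, then $\Sigma'\cap W$ is not $M^{\theta(W)+\epsilon}$-dense in $W$.
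\end{prop}

\begin{proof}
Implied constants depend on $G$, $E$ and $\epsilon$, and $o(1)$ refers to $M\to\infty$. We may replace $\epsilon$ by a constant multiple of itself.

For the first term in \eqref{eq:theta}, we use the following theorem of Salberger \cite{Sa} (see also \cite[Theorem 1.3]{Wa}). The rational points of height at most $H$ on a geometrically integral hypersurface of degree $D$ in $\Pj^{m+1}_\Q$ are zeroes of a form of degree $O_{D,m,\epsilon}(H^{(m+1)/(mD^{1/m})+\epsilon})$ that does not vanish on the hypersurface. A linear projection with bounded integer coefficients maps $\bar W$ birationally onto a hypersurface of the same degree \cite[Section 3]{BHS}. We take $D=A^m\vol(W)$ and $H\ll M^A$, and the factors $A$ cancel.

For the second term, let $I$ be a base and set $\Lambda=[G:G_I]$, $s=s(m,\Lambda)$, $\theta=m/(ds)$ and $k=\lfloor M^{\theta+3\epsilon}\rfloor$. We will show that some polynomial $P$ of degree $O(k)$ vanishes on $\Sigma\cap Z$, but not on $Z$.

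This suffices. Suppose that exactly $j$ of the $P\circ\pi_g$ ($g\in G$) are non-zero on $Z$, and take the $j$-th elementary symmetric function of all the $P\circ\pi_g$. On $Z$, it equals the product of these $j$ functions, one of which is $P$. It is $G$-invariant, so it is a polynomial of degree $O(k)$ in the coordinates of $X$. It vanishes on $\Sigma'\cap W=q(\Sigma\cap Z)$, but not on $W$.

Write $x_I=(x_i)_{i\in I}$. Choose monomials $b_1=1,b_2,\dots,b_f$ that form a basis of $\Qb(Z)$ over $\Qb(x_I)$. There is a non-zero $Q\in\Qb[x_I]$ such that each $Qx_jb_l$ is, on $Z$, a linear combination of the $b$'s with coefficients in $\Qb[x_I]$. As $Z$ varies in a bounded family, we can assume that $f$ and the degrees of all these polynomials are $O(1)$. Multiplication by $Q^\kappa$ then shows the following for $\mathcal P\subset\Z_{\ge0}^I$ finite and $\kappa\in\mathbb N$. The products of an $x_I^a$, $a\in\mathcal P$, with a monomial of degree at most $\kappa$ span on $Z$ a space of dimension at most
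\begin{equation}\label{eq:span}
f\cdot\big|\mathcal P+\{0,1,\dots,C\kappa\}^I\big|,\qquad C=O(1).
\end{equation}

The $N=fk^m$ monomials $x_I^ab_l$ with $0\le a_i<k$ are linearly independent on $Z$. If no $P$ as above exists, there are $N$ points of $\Sigma\cap Z$ at which their evaluation matrix has a determinant $\Delta\ne0$. Let $K$ be a Galois number field containing the coordinates of these points. For a place $v$ of $K$, the entries of the row of $x$ are bounded by
\[ \rho_v(x)=\prod_{i\in I}\max\{1,|x_i|_v\}^k\prod_{j=1}^d\max\{1,|x_j|_v\}^{C'},\qquad C'=O(1). \]
Here $|\cdot|_v$ extends a standard absolute value of $\Q$. Summing with the weights $[K_v:\Q_v]/[K:\Q]$, the numbers $\log\rho_v(x)$ add up to at most $(mk/d+O(1))\log M$.

Let $p$ be a prime with $M^\epsilon\le p\le kM^{-\epsilon}$ and let $v\mid p$. Call $x$ \emph{good} at $p$ if $p$ divides neither the leading coefficient nor the discriminant of the minimal polynomial of $x_1$ in $\Z[t]$. Let $\sigma$ be a Frobenius element at $v$. If $x$ is good and $g=g_x(\sigma)$, then $x$ is $v$-integral and $\Q(x)$ is unramified at $p$, so
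\[ u_i:=x_i^p-x_{g(i)}\quad\text{satisfies}\quad|u_i|_v\le1/p\qquad(i\in I). \]
Sort the good rows into at most $\Lambda$ classes according to the restriction of $g$ to $I$. Within a class, write $a_i=pq_i+r_i$ with $0\le r_i<p$, and expand
\[ x_I^a=\prod_{i\in I}x_i^{r_i}(u_i+x_{g(i)})^{q_i} \]
in powers of the $u_i$. Modulo $p^t$, only terms of degree less than $t$ in the $u_i$ remain. Substituting $u_i=x_i^p-x_{g(i)}$ back, each remaining term of $x_I^ab_l$ becomes a linear combination of products of two monomials. The first is an $x_I^{a'}$ with $a_i'<k$ and $\sum_ia_i'\le p(t+m)$. The second has degree at most $mk/p+O(1)=o(k)$. By \eqref{eq:span}, the good rows are congruent modulo $p^t$ to a matrix of rank at most
\[ \Lambda N\big(F_m(pt/k)+o(1)\big), \]
uniformly for $t\le mk/p$.

Let $b_p$ be the number of rows that are not good at $p$. Rescale these rows to be $v$-integral and apply Lemma \ref{lem:divisibility}. Since $p/k=o(1)$, the sum over $t$ is a Riemann sum, and we obtain
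\[ |\Delta|_v\le p^{-e_p}\prod_x\rho_v(x),\qquad e_p=\frac{Nk}p(s+o(1))-\frac{mkb_p}p. \]
Leading coefficients and discriminants are $O(M^{2d})$, so $\sum_pb_p(\log p)/p=o(N)$. At the other places, we use $|\Delta|_v\le\prod_x\rho_v(x)$, with an additional factor $N!$ if $v$ is infinite. The product formula and Mertens' estimate give
\[ 0\le Nk\log M\cdot\Big(\frac md-s(\theta+\epsilon)+o(1)\Big). \]
This contradicts $s\theta=m/d$.
\end{proof}

We now combine the two cases.

\begin{prop}\label{prop:count}
Let $X_1\subset X_0\subset X$ be closed subsets that do not depend on $M$, and let $m_0=\dim X_0$. Let $\theta_1\ge\dots\ge\theta_{m_0}\ge0$. Suppose that $\theta(W)\le\theta_m$ for every admissible $W\subset X_0$ of dimension $m$ that is not contained in $X_1$. Then for every $\epsilon>0$,
\[ |\Sigma'\cap(X_0\setminus X_1)|\ll M^{\theta_1+\dots+\theta_{m_0}+\epsilon}. \]
\end{prop}

\begin{proof}
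Let $\Sigma''=\Sigma'\cap(X_0\setminus X_1)$. Set $\theta_{m_0+1}=0$ and $T_m=M^{\theta_m+(m_0+2-m)\epsilon}$. Let $E$ be as in Proposition \ref{prop:large} for $\epsilon/(2A)$, and let $M$ be large. We show by descending induction on $m\ge1$ that there is no irreducible $W\subset X_0$ of dimension $m$ in which $Y=\Sigma''\cap W$ is $T_m$-dense.

Suppose that $W$ is such a variety and let $\delta=\lfloor T_{m+1}\rfloor$. The polynomials of degree at most $\delta$ that vanish on $Y$ define a closed subset of $X_0$ that contains $W$. Let $W_1\supset W$ be one of its components. Then $Y$ is $\delta$-dense in $W_1$, so $\dim W_1\le m$ by the inductive hypothesis. Hence $W_1=W$, and $W$ has level $\delta$. If $\deg W\ge E$, this contradicts Proposition \ref{prop:large}, as $T_m\ge\delta M^\epsilon$. Otherwise $W$ is admissible by Lemma \ref{lem:admissible}, and we contradict Proposition \ref{prop:bounded}.

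Starting from the components of $X_0$, we can therefore cut each variety of dimension $m\ge1$ by a hypersurface of degree at most $T_m$ without losing any point of $\Sigma''$. B\'ezout's theorem gives $|\Sigma''|\ll T_1\cdots T_{m_0}$, and $\epsilon$ was arbitrary.
\end{proof}

\section{The case of small volume}\label{sec:small}

From now on, $G$ is primitive. Let $\mu$ be its minimal degree, the least number of points moved by a non-trivial element. In this section, we work over $\C$.

Fix $V\in\mathbb N$ with $V<d$. Let $W$ be admissible with $\vol(W)\le V$, and let $Z$ and $\Gamma$ be as before. Then
\[ |\Gamma|\vol(W)=m!\sum_I[\C(Z):\C(x_I)], \]
where $I$ runs over the bases. The bases cover $\{1,\dots,d\}$, so the right-hand side is at least $d$. Hence $\Gamma\ne1$. Being normal in a primitive group, $\Gamma$ is transitive.

Let $W'\subset\Pj^d$ be the image of $\bar W$ and let $\Gamma'$ be the stabilizer of $Z$ in $S_d$. Then $\vol(W)=[\Gamma':\Gamma]\deg W'$. The generic binary form $f$ on $W'$ has Galois group $\Gamma'$ over $\C(W')$, so it defines an irreducible cover of degree $d$ of the normalization of $W'$.

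\begin{lem}\label{lem:branch}
The branch divisor of this cover has degree at most $b=4V\max\{2d/\mu,V\}$.
\end{lem}

\begin{proof}
Let $g\in\Gamma'\setminus\{1\}$ move fewer than $\mu/2$ points. Two conjugates of $g$ in the same coset of $\Gamma$ are equal, because their quotient moves fewer than $\mu$ points. So $g$ has at most $V$ conjugates in $\Gamma'$. Their supports cover $\{1,\dots,d\}$ by transitivity. Thus every non-trivial element of $\Gamma'$ moves at least $\mu'=\min\{\mu/2,d/V\}$ points.

Along a component of the branch divisor, the discriminant of $f$ vanishes to order at least $d$ minus the number of orbits of the inertia group. This is at least $\mu'/2$. The discriminant is a non-zero section of $\mathcal O(2d-2)$, so the branch divisor has degree at most $4dV/\mu'$.
\end{proof}

\begin{prop}\label{prop:curves}
Suppose that $\mu\ge\sqrt d$. Then the admissible curves of volume at most $V$ lie in a closed subset $X_0\subset X$ of dimension $O_V(\sqrt d)$.
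\end{prop}

\begin{proof}
Consider the irreducible curves $W'\subset\Pj^d$ of degree at most $V$ over which $f$ defines an irreducible cover of degree $d$ with at most $b$ branch points. They form a constructible subset of a Chow variety. We count parameters.

The normalization of $W'$ has genus at most $V^2$, so it depends on at most $3V^2$ parameters. The branch points give $b$ more, and they determine the cover up to finitely many possibilities. The root of $f$ is a function of degree $\deg W'\le V$ on the cover, so it depends on at most $2V+1$ parameters. These data determine $W'$. The union of all the $W'$ therefore has dimension at most $3V^2+b+2V+2$. Take for $X_0$ the preimage in $X$ of its closure.
\end{proof}

In higher dimension there are no admissible varieties of small volume at all, provided that $\mu$ is large. This comes from the following statement about families of plane curves with a small envelope. The deformation argument in its proof is modelled on \cite[Section 2]{CH}.

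\begin{lem}\label{lem:plane}
Let $\mathcal F$ be an irreducible curve in the projective space of plane curves of degree $a$, whose general member is reduced and irreducible. Suppose that the normalization of the incidence surface $\{(w,C)\in\Pj^2\times\mathcal F;\ w\in C\}$ is unramified over all curves in $\Pj^2$ outside a curve $R$ of degree at most $b$. Then $\deg\mathcal F$ is bounded in terms of $a$ and $b$.
\end{lem}

\begin{proof}
Blow up base points until the strict transforms of the general members of $\mathcal F$ have no common point. This takes at most $a^2$ blow-ups. Let $S$ be the resulting surface and let $R'\subset S$ be the union of the exceptional curves and the preimage of $R$. The pairs $(S,R')$ form a bounded family.

Let $C\subset S$ be an irreducible curve that is not contained in $R'$ and avoids the singular points of $R'$. Let $\tilde C$ be its normalization and let $B\subset\tilde C$ be the reduced preimage of $R'$. Define the line bundle
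\[ \mathcal N_C=\omega_{\tilde C}(B)\otimes\mathcal O(-K_S-R')|_{\tilde C}. \]
Consider an irreducible family of distinct such curves with parameter space $T$. After shrinking $T$ and making an \'etale base change, the normalizations form a smooth family $\mathcal Y\to T$. It comes with a map $\psi\colon\mathcal Y\to S$ for which $\psi^{-1}(R')$ is a disjoint union of sections. Pulling back $2$-forms with logarithmic poles along $R'$ and contracting with tangent vectors of $T$ gives a linear map from the tangent space of $T$ at $C$ to $H^0(\tilde C,\mathcal N_C)$. At the general point of $C$, it is the usual normal displacement, so it is injective.

Now take $T=\mathcal F$. As there are no base points, the general member avoids the singular points of $R'$, and $\psi$ contracts no curve that dominates $T$. By our hypothesis on $R$, the map $\psi$ is \'etale along $\tilde C\setminus B$ for general $C$. At a general point of a component of $\psi^{-1}(R')$, it has the form $(u,v)\mapsto(u,v^j)$ in local analytic coordinates. So it pulls back $du\wedge dv/v$ to $j\,du\wedge dv/v$. The resulting section of $\mathcal N_C$ thus has no zeroes, and $\deg\mathcal N_C=0$.

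Let $\mathcal T$ be the set of all plane curves of degree $a$ whose strict transform $C$ is as above and satisfies $\deg\mathcal N_C=0$. For these, $h^0(\mathcal N_C)\le1$, so $\dim\mathcal T\le1$. Hence $\mathcal F$ is a component of the closure of $\mathcal T$. The degree of $\mathcal N_C$ depends only on the genus of $\tilde C$, on $|B|$ and on $(K_S+R')\cdot C$. These are constructible functions in families, by generic simultaneous normalization and noetherian induction. So $\mathcal T$ varies in a constructible family along with $(S,R')$, and the degrees of the components of its closure are bounded.
\end{proof}

\begin{prop}\label{prop:surfaces}
If $\mu\ge d/3$ and $d$ is large in terms of $V$, then every admissible $W$ of dimension $m\ge2$ has $\vol(W)>V$.
\end{prop}

\begin{proof}
Suppose that $\vol(W)\le V$. Proportionality of the $dx_i$ on $Z$ is a $G$-invariant equivalence relation with at least two classes. By primitivity, the $dx_i$ are pairwise non-proportional.

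Cut $W'$ by $m-2$ general hyperplanes to obtain a surface $W''$ of degree at most $V$. Its preimage in $Z$ is irreducible by Bertini's theorem, and the $dx_i$ remain pairwise non-proportional on it. The proof of Lemma \ref{lem:branch} applies to $W''$ and gives a branch divisor of degree $O_V(1)$. Project $W''$ generically onto $\Pj^2$ and let $Y$ be the normalization of $\Pj^2$ in $\C(W'')(x_1)$. Then $Y\to\Pj^2$ is unramified outside a curve $R$ of degree $O_V(1)$.

A level curve $x_1=\text{const}$ on $Y$ maps into a hyperplane section of $W''$. So the components of the general level curves map to plane curves of degree at most $V$, and these form an irreducible one-parameter family $\mathcal F$. Its incidence surface is dominated by $Y$, so Lemma \ref{lem:plane} gives $\deg\mathcal F=O_V(1)$.

On the other hand, the $d$ points of $Y$ above a general point of $W''$ give members of $\mathcal F$ through one general point of $\Pj^2$, with $d$ distinct tangent directions. No member is singular at a general point of $\Pj^2$. Hence $d\le\deg\mathcal F=O_V(1)$.
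\end{proof}

\section{Bases with small orbits}\label{sec:bases}

In view of \eqref{eq:thetaorbit}, we look for bases $I$ of $G$-invariant matroids for which $[G:G_I]$ is much smaller than $d^m$. In this section, $S$ is a subset of $G$ that is stable under conjugation, and $\nu(S)=|\{s(1);\ s\in S\}|$.

\begin{lem}\label{lem:connected}
Suppose that $S$ generates a transitive group. Then every $G$-invariant matroid of rank $m\ge1$ has a base $I=\{i_1,\dots,i_m\}$ in which each $i_j$ with $j\ge2$ is of the form $s(i_l)$ with $s\in S$ and $l<j$. In particular, $[G:G_I]\le d\,\nu(S)^{m-1}$.
\end{lem}

\begin{proof}
Let $I$ be independent with $1\le|I|<m$. Its closure is a non-empty proper subset, so it is not preserved by some $s\in S$. Then $s(i)$ lies outside the closure for some $i\in I$, and we add it to $I$. The $G_I$-orbit of $s(i)$ is contained in $\{s'(i);\ s'\in S\}$.
\end{proof}

For groups such as $\mathrm{AGL}_r(\mathbb F_2)$, the matroid of the underlying affine geometry has no base with small orbit. The next lemma excludes such matroids by using representability over $\C$. It relies on the isotropic position of Barthe \cite{Ba}, which Dvir, Saraf and Wigderson \cite{DSW} applied to related problems of Sylvester--Gallai type.

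We say that $S$ has \emph{gap} $\gamma\in(0,1]$ if every map $\varphi$ from $\{1,\dots,d\}$ to a Hilbert space satisfies
\[ \mathbb E_{s,i}\|\varphi(s(i))-\varphi(i)\|^2\ge\gamma\,\mathbb E_{i,j}\|\varphi(j)-\varphi(i)\|^2. \]
Here $\mathbb E$ denotes the average over $s\in S$ and $i,j\in\{1,\dots,d\}$.

\begin{lem}\label{lem:matching}
Suppose that $S$ has gap $\gamma$. Then every $G$-invariant matroid of rank $m\ge4$ that is representable over $\C$ has a base $I$ with $[G:G_I]\le|S|\,d^{(1-\gamma/32)m}$.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_d\in\C^m$ represent the matroid. For $\omega\in\mathbb R^d$, the Cauchy--Binet formula gives
\[ \Psi(\omega):=\log\det\sum_ie^{\omega_i}v_iv_i^*=\log\sum_I|\det(v_i)_{i\in I}|^2\prod_{i\in I}e^{\omega_i}. \]
Averaging over the $G$-translates of one base shows that $\Psi(\omega)-\frac md\sum_i\omega_i$ is bounded from below. Its gradient therefore takes arbitrarily small values. Rescale the $v_i$ accordingly and apply a linear transformation, so that $\sum_iv_iv_i^*$ becomes the identity. Then $|v_i|^2=\partial\Psi/\partial\omega_i$, so we can assume that $|v_i|^2\ge m/(2d)$.

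Let $u_i=v_i/|v_i|$. If $P_U$ is the orthogonal projection onto a subspace $U$, then
\begin{equation}\label{eq:isotropic}
\mathbb E_i|P_Uu_i|^2\le2\dim U/m.
\end{equation}
Set $\varphi(i)=u_iu_i^*$, with the Hilbert--Schmidt norm. Then $\|\varphi(i)-\varphi(j)\|^2=2-2|\langle u_i,u_j\rangle|^2$, and by \eqref{eq:isotropic} its average is at least $2-4/m\ge1$. So there is an $s\in S$ with $\mathbb E_i\|\varphi(s(i))-\varphi(i)\|^2\ge\gamma$.

Suppose that $u_i$ and $u_j$ are linearly dependent modulo $U$. Then either $\varphi(i)=\varphi(j)$, or their span is a plane that contains a unit vector $w\in U$. In the second case, the smaller eigenvalue of their Gram matrix gives
\[ |\langle u_i,w\rangle|^2+|\langle u_j,w\rangle|^2\ge1-|\langle u_i,u_j\rangle|\ge\tfrac14\|\varphi(i)-\varphi(j)\|^2. \]
In both cases, $\|\varphi(i)-\varphi(j)\|^2\le4(|P_Uu_i|^2+|P_Uu_j|^2)$. By \eqref{eq:isotropic}, whenever $\dim U<\gamma m/16$ there is an $i$ for which $u_i$ and $u_{s(i)}$ are independent modulo $U$.

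We can thus choose successively an independent set $\{i_1,s(i_1),\dots,i_t,s(i_t)\}$ with $t=\lceil\gamma m/32\rceil$. Extend it to a base $I$. The restriction of $g\in G$ to $I$ is determined by $gsg^{-1}\in S$ and by the images of the $m-t$ elements of $I$ other than the $s(i_j)$.
\end{proof}

We say that $G$ is of \emph{Cameron type} $(r,s,t)$ if $A_r^t\subset G\subset S_r\wr S_t$ acts on the $t$-tuples of $s$-element subsets of $\{1,\dots,r\}$, where $r\ge3$ and $1\le s\le r/2$. The case $st=1$ gives $A_d$ and $S_d$, and the case $st=2$ gives the exceptional groups. We use the following results.
\begin{itemize}
\item If $G$ is not of Cameron type and $d>24$, then $|G|<d^{1+\log_2d}$ (Mar\'oti \cite[Theorem 1.1]{Ma}).
\item If $G$ is not of Cameron type, then $\mu\ge d/3$. If $G$ does not contain $A_d$, then $\mu>2(\sqrt d-1)$ (Liebeck--Saxl \cite[Theorem 2 and Corollary 3]{LS}).
\end{itemize}

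\begin{prop}\label{prop:groups}
There are absolute constants $m_1$ and $c_1>0$ with the following property. If $G$ is not of Cameron type, then every $G$-invariant matroid of rank $m\ge m_1$ that is representable over $\C$ has a base $I$ with $[G:G_I]^{1/m}\le d^{1-c_1}$.
\end{prop}

\begin{proof}
All constants in this proof are absolute. By Lemmas \ref{lem:connected} and \ref{lem:matching}, it suffices to establish one of the following:
\begin{enumerate}[label=(\alph*)]
\item $|G|\le d^{O(1)}$;
\item $d$ is large and some $S$ with $\nu(S)\ll\sqrt d$ generates a transitive group;
\item some $S$ with $|S|\le d^{O(1)}$ has a gap $\gamma\gg1$.
\end{enumerate}
If $|G|$ is bounded, then (a) holds, so we can assume that $d$ is large. We go through the possibilities for the socle of $G$, which is transitive (see \cite[Chapter 4]{DM}).

If the socle is abelian, then it is regular. Taking it as $S$ gives (c) with $\gamma=1$.

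Suppose that the socle is $T^t$ with $T$ non-abelian simple and $t\ge2$. Let $S$ be the union of the $t$ factors. By the O'Nan--Scott theorem, either each factor has orbits of size $d^{1/t}$, or $d=|T|^u$ for an integer $u$ with $t/2\le u\le t$. In the first case, $\nu(S)\le td^{1/t}\ll\sqrt d$. In the second case, $\nu(S)\le2ud^{1/u}\ll\sqrt d$ if $u\ge2$. If $u=1$, then $|G|\le2|\mathrm{Aut}(T)|^2\le2d^4$, because $T$ is generated by two elements. So (a) or (b) holds.

Suppose that the socle is $A_r$, with $r$ large. If $d<r^6$, then $G$ acts on subsets by \cite[Theorem 5.2A]{DM}, and so is of Cameron type. Hence $d\ge r^6$, and the set of $3$-cycles gives (b).

Finally, suppose that the socle $T$ is of Lie type over $\mathbb F_q$, of untwisted rank $r$. Then $|G|\le q^{O(r^2)}$, and $\log d\gg r\log q$ by Landazuri--Seitz \cite{LaSe}. If $r\le8$, we get (a). Otherwise $T$ is classical, and a long root element differs from the identity by a matrix of rank at most $2$ on the natural module. It therefore has $q^{O(r)}$ conjugates in $T$. Since $|\mathrm{Out}(T)|\le q^{O(r)}$, its class $S$ in $G$ has $d^{O(1)}$ elements.

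By a theorem of Gluck \cite{Gl}, there is an absolute $\gamma>0$ such that $|\chi(s)|\le(1-\gamma)\chi(1)$ for all $s\in T\setminus\{1\}$ and all non-trivial irreducible characters $\chi$ of $T$. As $T$ is transitive, averaging over $S$ has norm at most $1-\gamma$ on the functions of mean zero. So $S$ has gap $\gamma$, and (c) holds.
\end{proof}

\section{Counting algebraic numbers with given Galois group}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m_1$ and $c_1$ be as in Proposition \ref{prop:groups}, with $m_1\ge2$. Fix $V$ so large that $2m_1V^{-1/m_1}\le\eta/4$. In this proof, $o(1)$ refers to $d\to\infty$ and is uniform in $G$. Set $\ell=\log|G|$.

If $G$ is of Cameron type with $st\ge3$, then $d\gg r^3$ and $d\ge2^{st}$, so $rst\ll d^{1/3}\log d$ and $\ell\le d^{0.4}$ for large $d$. If $G$ is exceptional, then $\ell\ll\sqrt d\log d$. If $G$ is not of Cameron type, then $\ell\ll(\log d)^2$.

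We now choose $\theta_2\ge\dots\ge\theta_d$ such that $\theta(W)\le\theta_m$ for every admissible $W$ of dimension $m\ge2$.

\subsubsection*{Large dimension}
For $m\ge d^{3/4}$, we can take $\theta_m=(2+o(1))/d$ by \eqref{eq:hoeffding}. For $\ell\le m<d^{3/4}$, we can take $\theta_m=e^2/d$ by \eqref{eq:thetaorbit}. The first range contributes $2+o(1)$ to $\sum_m\theta_m$ and the second contributes $o(1)$.

\subsubsection*{Small dimension}
It remains to choose $\theta_m$ for $2\le m<\ell$ and to estimate $\beta=\sum_{2\le m<\ell}\theta_m$.

Suppose that $G$ is not of Cameron type. For $m<m_1$, Proposition \ref{prop:surfaces} and \eqref{eq:theta} allow us to take $\theta_m=2V^{-1/m_1}$. For $m\ge m_1$, Proposition \ref{prop:groups} allows $\theta_m=ed^{-c_1}$. Hence $\beta\le\eta/4+o(1)$.

If $G$ is of Cameron type, we apply Lemma \ref{lem:connected} to the set $S$ of all $3$-cycles in the factors of $A_r^t$. A $3$-cycle exchanges at most one element of a subset, so $\nu(S)\le1+rst$. If $st\ge3$, then $\nu(S)\le d^{0.4}$, and we take $\theta_m=ed^{1/m-0.6}$. The terms with $m\le10$ add up to $O(d^{-0.1})$, and so do the others. Hence $\beta=o(1)$.

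Suppose that $G$ is exceptional. Each of the $d$ points is named by two out of $K$ symbols: two elements of $\{1,\dots,r\}$ with $K=r$, or a row and a column with $K=2r$. In both cases, $rK=(2+o(1))d$. The base $I$ from Lemma \ref{lem:connected} involves at most $m+1$ symbols. Let $m<K$ and write $(r)_a=r(r-1)\cdots(r-a+1)$. Then $[G:G_I]$ is at most $(r)_{m+1}$ in the first case, and at most $2(r)_a(r)_b$ for some $a,b\le r$ with $a+b=m+1$ in the second. By the inequality of arithmetic and geometric means, we can take
\[ \theta_m=\frac ed(2r)^{1/m}\,r\Big(1-\frac{m-1}{2K}\Big)\qquad(2\le m<K). \]
These terms add up to $(e/d)(3/4+o(1))rK=3e/2+o(1)$. For $K\le m<\ell$, we take $\theta_m=e|G|^{1/m}/d$. This keeps the sequence non-increasing, since $|G|^{1/K}\le2^{1/K}(r+1)/2$. We have $|G|^{1/m}\ll r^{K/m}$ and $\ell\ll r\log r$, so these terms add up to $o(1)$. Hence $\beta=3e/2+o(1)$.

In every case, the sequence $(\theta_m)_{m\ge2}$ is non-increasing for large $d$, and $\theta_2\le\eta/4$.

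\subsubsection*{Curves}
Let $X_0$ be the closed set from Proposition \ref{prop:curves}. For large $d$, its dimension is less than $d^{3/4}$. We count the points inside and outside $X_0$ separately.

Every admissible curve has $\theta(W)\le2$. We apply Proposition \ref{prop:count} to $\emptyset\subset X_0$ with $\theta_1=2$. The range $m\ge d^{3/4}$ does not occur, so
\[ |\Sigma'\cap X_0|\ll M^{2+\beta+o(1)}. \]

An admissible curve that is not contained in $X_0$ has volume greater than $V$, so $\theta(W)\le2/V$. We apply Proposition \ref{prop:count} to $X_0\subset X$ with $\theta_1=\max\{2/V,\theta_2\}\le\eta/4$ and obtain
\[ |\Sigma'\setminus X_0|\ll M^{2+\beta+\eta/4+o(1)}. \]
Since $N(G,M)\le d\,|\Sigma'|$, both parts of the theorem follow for $d$ large in terms of $\eta$.
\end{proof}

\end{document}
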